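# Equations for affine Schubert varieties and local models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Schubert variety in the affine flag variety of a split simply connected group is cut out, as a scheme and in every characteristic, by lattice inclusions in representations of the jet group whose weights are bounded by a fundamental weight. The same conditions give a flat moduli description of the Pappas–Zhu local model in every split type, at every parahoric level, and for every coweight. We also prove the Finkelberg–Mirković reducedness conjecture in type $C$ and in all components of type $A$. In the other types, where that conjecture is false, we give the missing equations.

## 1. Introduction

### 1.1. The problem and previous results

Kottwitz and Rapoport [KR] asked whether the admissible set, which indexes the strata of a local model, equals the permissible set, which is defined by lattice inclusions. This holds for minuscule coweights in the classical types [KR, Sm] and fails for general coweights [HN]. Sauermann [Sa] showed that it also fails for the minuscule coweights of $E_6$ and $E_7$.

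The underlying problem is to find linear-algebra conditions that define local models and affine Schubert varieties *as schemes*. The best known results are the following.

- Lourenço, Richarz, Viehmann and Wedhorn [LRVW], building on [HH, Sc], give a uniform description of v-sheaf local models by lattice inclusions in algebraic representations. This proves topological flatness and leaves the scheme structure open.
- Flat moduli descriptions are known case by case for classical groups and minuscule coweights, for example in [Gö, Luo, YZZ].
- Finkelberg and Mirković [FM] proposed to define spherical Schubert varieties by pole bounds in algebraic representations. Their schemes are reduced for $\mathrm{SL}_n$ [KMWY]; see also [MWY]. Besson, Hong and Yu [BHY] found nonreduced examples in every type other than $A$ and $C$. They note that type $C$ is open, and that [KMWY] does not treat the non-neutral components in type $A$.

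So ordinary representations cannot give a uniform answer. We show that one obtains a uniform answer by allowing derivatives of the loop.

### 1.2. Results

Let $G$ be a split, simply connected, almost simple group over $\mathbb Z$. Let $T$ be a maximal torus, $W_0$ the Weyl group, and $\omega_1,\dots,\omega_r$ the fundamental weights. Write $\nu^+$ for the dominant conjugate of a weight $\nu$. A module *has weights $\le\lambda$* if $\nu^+\le\lambda$ for all its $T$-weights $\nu$, and similarly for $<\lambda$.

The *jet group* is $JG(R)=G(R[[\varepsilon]])$. A *jet representation* is a representation $V$ of $JG$ on a free module of finite rank. A loop $g\in LG(R)=G(R((t)))$ acts on $V\otimes R((t))$ through its Taylor expansion $g(t+\varepsilon)$. We call $V$ *fundamental* if it has weights $\le\omega_i$ for some $i$, or if all its weights are zero.

The ring $\mathcal O(JG)$ is graded by the number of derivatives. An element has *weight $\le\lambda$* if it is a matrix coefficient of a jet representation with weights $\le\lambda$.

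Let $I$ be the standard Iwahori subgroup. For $w$ in the affine Weyl group, let $X_w\subset LG$ be the reduced closure of $IwI$. For a $k[[t]]$-lattice $\Lambda\subset V((t))$, put $\Lambda_R=\Lambda\otimes R[[t]]$.

**Theorem A.** *Let $k$ be an algebraically closed field and $R$ a $k$-algebra. A loop $g\in LG(R)$ lies in $X_w(R)$ if and only if $g\Lambda_R\subset\Lambda'_R$ for every pair of $I$-stable lattices in a fundamental jet representation with $w\Lambda\subset\Lambda'$. One pair for each fundamental weight suffices.*

The content lies in the bound on the weights, which does not depend on $w$.

Now let $\tilde G=G\rtimes T'$ be a split reductive group with derived group $G$ and maximal torus $\tilde T=T\times T'$. Fix extensions of the $\omega_i$ to $\tilde T$. For a dominant cocharacter $\mu$ of $\tilde T$, put $n_i=-\langle\omega_i,w_0\mu\rangle$. Let $d_i$ be the dimension of the local Weyl module of highest weight $\omega_i$ (§4).

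**Theorem B.** *Let $k$ be any field.*

1. *There are homogeneous $f_{ij}\in\mathcal O(JG)$ of weight $\le\omega_i$, for $1\le i\le r$ and $1\le j\le d_i^2$, with the following property. For each dominant cocharacter $\mu$ of $T$, the Schubert variety $\mathrm{Gr}_{\le\mu}$ is defined as a scheme by conditions*
$$t^{n_i}\Big(f_{ij}+\sum_{l=1}^{\deg f_{ij}}t^{-l}f_{ijl}\Big)(g)\in R[[t]].$$
*Here $f_{ijl}\in\mathcal O(JG)\otimes k$ depends on $\mu$, has weight $<\omega_i$, and has degree $\deg f_{ij}-l$.*

2. *Let $\tilde G$ be $\mathrm{GL}_{r+1}$ or $\mathrm{GSp}_{2r}$, and let $\chi$ be the determinant or the similitude character. Let $\mu$ have weights $\mu_1\le\mu_2\le\cdots$ on the standard representation. Then $\mathrm{Gr}_{\le\mu}$ is defined as a scheme by $\chi(g)\in t^{\langle\chi,\mu\rangle}R[[t]]^\times$ together with the condition that, for $i\le r$, all $i\times i$ minors of $g$ lie in $t^{\mu_1+\dots+\mu_i}R[[t]]$. In particular, all Finkelberg–Mirković schemes of types $A$ and $C$ are reduced.*

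For example, suppose that $\operatorname{char}k=0$ and that $\omega_i$ is the highest root. The corresponding functions are the entries of $\operatorname{Ad}g$, of $g'g^{-1}$ and of $g^{-1}g'$, together with $(g'g^{-1},g'g^{-1})$. The last one is the classical counterpart of the Sugawara operators used in [BHY].

We turn to local models. Let $O$ be a discrete valuation ring with uniformizer $\varpi$, fraction field $K$ and residue field $k$. Let $\tilde{\mathcal G}=\mathcal G\rtimes T'$ be the group scheme over $O[u]$ attached to a standard parahoric subgroup as in [PZ]. It is smooth and affine with connected fibres. It equals $\tilde G$ where $u\ne0$, and it is the given parahoric over $k[[u]]$ and over $K[[u]]$.

Put $z=u-\varpi$, and form loop groups in the variable $z$. The *local model* $M_\mu$ is the schematic closure of $\mathrm{Gr}_{\le\mu,K}$ in $L\tilde{\mathcal G}/L^+\tilde{\mathcal G}$.

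Define $J\tilde{\mathcal G}$ over $O[u]$ by $J\tilde{\mathcal G}(R)=\tilde{\mathcal G}(R[[\varepsilon]])$, where $u\mapsto u+\varepsilon$. Let $V$ be a fundamental representation of it on a finite projective $O[u]$-module. A *lattice* is a finite projective $O[u]$-submodule $\Lambda\subset V[1/z]$ with $\Lambda[1/z]=V[1/z]$, such that $L^+\tilde{\mathcal G}(R)$ preserves $\Lambda_R=\Lambda\otimes R[[z]]$ for all $R$.

**Theorem C.** *The local model $M_\mu$ is the subfunctor defined by $g\Lambda_R\subset\Lambda'_R$ for all pairs of lattices in fundamental representations with $z^\mu\Lambda\subset\Lambda'$. Finitely many pairs suffice. In particular, this moduli problem is flat over $O$.*

This includes Sauermann's cases at every parahoric level. The proof also shows that the special fibre is the reduced admissible locus. That is a theorem of Zhu and Pappas–Zhu [Zh, PZ], which we do not use.

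We treat only split groups. The terms $f_{ijl}$ are produced by a recursion, and we give no closed formula for them.

### 1.3. Method

We filter the coordinate ring of a Schubert variety in $LG$ by highest weights, and show that each graded piece is determined by the fundamental ones. This filtration was studied for $L^+G$ and $I$ in characteristic zero in [FKM, FKMO], which suggested our approach. To handle all Schubert varieties and all characteristics we use canonical bases.

## 2. Canonical bases

Let $U$ be Lusztig's integral form of the level-zero modified quantum affine algebra of $G$, specialized at $q=1$. It has idempotents $1_\nu$, generators $e_s^{(n)},f_s^{(n)}$ indexed by the simple affine reflections $s$, and a canonical basis $B$. It is graded by left weight, right weight and degree, where $\deg t=1$.

The algebra $U$ is the modified Kostant form of $U(\mathfrak g[t^{\pm1}])$. By [Ga], the algebra $U^+$ generated by the $e_s^{(n)}$ is the graded distribution algebra of the pro-unipotent radical of $I$. The algebra $U$ acts on $V[t^{\pm1}]$ for each jet representation $V$, and on tensor products of such modules.

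The letter $\pi$ always denotes a finite set of dominant weights that is closed under going down in the dominance order. We use three published results.

**(B1)** [Ka2] The basis $B$ is a crystal. For each $s$ it is a disjoint union of finite *$s$-strings* $b_0,\dots,b_l$, with *head* $b_0$. Here $\tilde f_sb_j=b_{j+1}$, $\varepsilon_s(b_j)=j$, $\varphi_s(b_j)=l-j$, and $\langle\operatorname{wt}b,\alpha_s^\vee\rangle=\varphi_s(b)-\varepsilon_s(b)$. Moreover
$$f_s^{(n)}b=\binom{\varepsilon_s(b)+n}{n}\tilde f_s^{\,n}b+\sum_{\varepsilon_s(b')>\varepsilon_s(b)+n}c_{b'}b', \tag{2.1}$$
and the same formula holds with $e_s,\tilde e_s,\varphi_s$.

The maps $S_s$ that reverse the $s$-strings define an action of the affine Weyl group. An element is *extremal* if every element of its orbit lies at an end of each of its strings. An anti-automorphism of $U$ fixes $e_s$ and $f_s$ and preserves $B$, so there is also a right-handed crystal structure.

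**(B2)** [Lu, §§23.3, 25.2] Let $\xi,\eta$ be dominant affine weights of equal level. The kernel of the surjection $U1_{\xi-\eta}\to V(\xi)\otimes V(-\eta)$ is spanned by a subset of $B$. It is the left ideal generated by the $f_s^{(n)}1_{\xi-\eta}$ with $n>\langle\xi,\alpha_s^\vee\rangle$ and the $e_s^{(n)}1_{\xi-\eta}$ with $n>\langle\eta,\alpha_s^\vee\rangle$.

**(B3)** ([BN, Theorem 4.16 and §6], building on [Ka3]; see the summary in [Na].) There is a partition $B=\bigsqcup B[\lambda]$, indexed by dominant weights, with the following properties.

(a) We have $1_\nu\in B[\nu^+]$, and elements of $B[\lambda]$ have left and right weights $\le\lambda$. The span $J_\pi$ of the $B[\lambda]$ with $\lambda\notin\pi$ is a two-sided ideal. So $B[\lambda]$ is a basis of a bimodule $\mathbb V_\lambda=J_{\pi\setminus\lambda}/J_\pi$, where $\pi$ is any set in which $\lambda$ is maximal.

(b) Put $R_\lambda=1_\lambda\mathbb V_\lambda1_\lambda$. The ring $R_{\omega_i}$ is a Laurent polynomial ring in one variable of degree $1$. If $\lambda=\omega_{i_1}+\dots+\omega_{i_m}$, the coproduct identifies $R_\lambda$ with the ring of elements of $\mathbb Z[t_1^{\pm1},\dots,t_m^{\pm1}]$ that are symmetric in each group of variables $\{t_a:i_a=i\}$.

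(c) The modules $V(\lambda)=\mathbb V_\lambda1_\lambda$ and $V^o(\lambda)=1_\lambda\mathbb V_\lambda$ are free over $R_\lambda$, and $\mathbb V_\lambda=V(\lambda)\otimes_{R_\lambda}V^o(\lambda)$. They have bases $x_p$ and $y_q$ indexed by a finite set $\mathfrak B_\lambda$, with $|\mathfrak B_\lambda|=\prod_a|\mathfrak B_{\omega_{i_a}}|$. We have $B[\lambda]=\{x_ps_cy_q\}$, where $s_c$ runs over products of Laurent Schur polynomials in the groups of variables. Each weight in $W_0\lambda$ occurs for exactly one $p$.

(d) The set $\mathfrak B_\lambda$ is a crystal. A left crystal operator acts on $x_ps_cy_q$ by acting on $p$ and multiplying $s_c$ by an invertible monomial that does not depend on $c$ or $q$. The same holds on the right. Extremal elements of $B[\lambda]$ have weight in $W_0\lambda$.

Let $P_s$ be the minimal parahoric subgroup attached to $s$. For a reduced word $w=s_1\cdots s_n$, put
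$$U_w=\sum f_{s_1}^{(j_1)}\cdots f_{s_n}^{(j_n)}U^+1_\nu=\sum_\nu\operatorname{Dist}(P_{s_1})\cdots\operatorname{Dist}(P_{s_n})1_\nu .$$

**Lemma 1.** *The space $U_w$ is spanned by a subset $B_w\subset B$. Each $s$-string meets $B_w$ in the empty set, the whole string, or its head. The union of the $s$-strings meeting $B_w$ is $B_{\max(w,sw)}$. The analogous statements hold on the right.*

*Proof.* By [Ka1], the span of the monomials $f_{s_1}^{(j_1)}\cdots f_{s_n}^{(j_n)}$ has as basis a subset $B_w(\infty)$ of the canonical basis of $U^-$, and this subset has the stated string properties. By [Ka2], $B=\bigsqcup_\nu B(\infty)\otimes T_\nu\otimes B(-\infty)$ as a crystal. Let $B_w$ consist of the elements whose first factor $b_1$ lies in $B_w(\infty)$.

The map in (B2) sends $U_w$ into $V_w(\xi)\otimes V(-\eta)$, where $V_w(\xi)$ is the Demazure module. At the quantum level this subspace is stable under the bar involution, because the quasi-$R$-matrix acts on the first factor by raising operators. So it is spanned by the images of elements of $B_w$. Letting $\xi$ and $\eta$ grow shows that $U_w$ lies in the span of $B_w$. Equality holds because the products $b_1b_21_\nu$ are unitriangular with respect to $B$.

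By the tensor product rule, $\varepsilon_s(b)\ge\varepsilon_s(b_1)$, with equality when $\tilde f_s$ acts on $b_1$. This transfers the string properties to $B_w$. Finally, the anti-automorphism in (B1) sends $U_w$ to $U_{w^{-1}}$. ∎

**Lemma 2.** *The ideal $J_\pi$ annihilates every unital $U$-module all of whose weights $\nu$ satisfy $\nu^+\in\pi$.*

*Proof.* Let $v$ be a weight vector, and suppose that $J_\pi v\ne0$. Among the $b\in B\cap J_\pi$ with $bv\ne0$, let $\Sigma$ be the set of those whose left weight has maximal length. Take $b\in\Sigma$ and any $s$. By symmetry assume $n=\langle\operatorname{wt}b,\alpha_s^\vee\rangle\ge0$.

Choose $w$ with $b\in B_w$ and $sw<w$. By (B2), the map $x\mapsto xv$ factors through some $V(\xi)\otimes V(-\eta)$. Since $V_w(\xi)$ has finite rank, only finitely many elements of $B_w$ of given weights and degree act nontrivially on $v$. So descending induction on $\varepsilon_s$ is legitimate.

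If $\varepsilon_s(b)>0$, this induction and (2.1) give
$$bv\in\sum_{j>0}f_s^{(j)}1_{\operatorname{wt}b+j\alpha_s}J_\pi v .$$
The right side is zero by maximality. Hence $b$ is a head. By (2.1), $e_s^{(n)}S_sb$ is $b$ plus a combination of elements of $B\cap J_\pi$ that are not heads, and these kill $v$. Therefore $S_sb\in\Sigma$.

It follows that $b$ is extremal. By (B3)(d), $(\operatorname{wt}b)^+\notin\pi$, a contradiction. ∎

## 3. Generation by extremal weight spaces

A collection of subsets $S\subset B[\lambda]$ is a *Demazure family* if each member $S$ satisfies the following conditions.

- The span of $S$ in $\mathbb V_\lambda$ is stable under $U^+$. The degrees in $S$ are bounded below, with finitely many elements in each degree.
- Each $s$-string meets $S$ in the empty set, the whole string, or its head.
- The union $S^s$ of the $s$-strings meeting $S$ belongs to the family, and its span is stable under the $f_s^{(n)}$.

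**Lemma 3.** *If $S$ belongs to a Demazure family, its span is generated over $U^+$ by its weight spaces with weights in $W_0\lambda$.*

*Proof.* It suffices to prove this over every field. Let $E$ be the span of $S$. Let $\psi\neq0$ be a homogeneous functional on $E$, supported in left weight $\nu$, that kills $e_s^{(j)}E$ for all $s$ and all $j>0$. By the graded Nakayama lemma, we must show that $\nu\in W_0\lambda$. Let $\Sigma\subset S$ be the support of $\psi$.

*Step 1: if $b\in\Sigma$, then $\tilde f_sb\notin S$.* Suppose that $b$ and $\tilde f_sb$ lie in $S$. Then so does their whole string. Apply $e_s^{(\varphi_s(b))}$ to its last element. By (2.1) we get $b$ plus a combination of elements $b'\in S$ of the same weight with larger $\varphi_s$, hence with larger $\varepsilon_s$. Such a $b'$ is neither first nor last in its string, so $\tilde f_sb'\in S$. Descending induction gives $b\in\sum_{j>0}e_s^{(j)}E$, so $\psi(b)=0$.

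In particular, each $b\in\Sigma$ lies at an end of each of its strings.

*Step 2: reflection of $\psi$.* Suppose that $n=\langle\nu,\alpha_s^\vee\rangle>0$, so that $\Sigma$ consists of heads. Let $E^s$ be the span of $S^s$. By (2.1) and descending induction, $E^s=\sum_jf_s^{(j)}E$. Extend $\psi$ by zero on $S^s\setminus S$. By (2.1), the extension kills $f_s^{(j)}E^s$ for $j>0$.

Let $N\subset U^+$ be the augmentation ideal of the distribution algebra of the pro-unipotent radical of $P_s$. This radical is normal in $P_s$, so $NE^s\subset\sum_jf_s^{(j)}NE$. Hence $\psi$ kills $NE^s$.

The representative $\dot s$ normalizes $N$ and exchanges $e_s$ and $f_s$ up to sign. So $\psi'=\psi\circ\dot s$ kills $NE^s$ and all $e_s^{(j)}E^s$ with $j>0$. It is therefore a $U^+$-invariant functional on $E^s$. Since $\psi$ kills the images of $f_s^{(j)}$ for $j>0$ and of $e_s^{(j)}$ for $j>n$, we have $\psi'=\pm\psi\circ e_s^{(n)}$. By (2.1), the support of $\psi'$ is $S_s\Sigma$.

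*Step 3.* Call a step $b\mapsto S_sb$ *descending* if $\langle\operatorname{wt}b,\alpha_s^\vee\rangle\ge0$. By Steps 1 and 2, every element reached from $\Sigma$ by descending steps lies at an end of each of its strings. This property depends only on the image in the finite crystal $\mathfrak B_\lambda$.

In $\mathfrak B_\lambda$, every descending step $p\mapsto S_sp\ne p$ can be undone by descending steps; compare [AK]. Indeed, choose a positive system for which $\operatorname{wt}p$ is dominant. Choose a regular translation whose inversions have their finite parts in that system. A suitable multiple of it has $\alpha_s$ as an inversion and acts trivially on $\mathfrak B_\lambda$. A reduced word for this multiple, in which $s$ is applied first, gives a closed descending path.

So descending steps reach the whole orbit in $\mathfrak B_\lambda$. The elements of $\Sigma$ are therefore extremal, and $\nu\in W_0\lambda$ by (B3)(d). ∎

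A *Schubert union* is a reduced finite union $X=\bigcup X_w\subset LG$ over a field. It is an affine scheme. Put $U_X=\sum U_w$ and $B_X=\bigcup B_w$, and define
$$E_\lambda(X)=\text{the }\mathbb Z\text{-span of }B_X\cap B[\lambda]\text{ in }\mathbb V_\lambda .$$

By Lemma 1, the sets $B_X\cap B[\lambda]$ form a Demazure family on both sides. The finiteness condition holds because, modulo $J_\pi$, the exponents in the definition of $U_w$ are bounded. Lemma 3 and its right-handed version give:

**Corollary 4.** *As a $U^+$-bimodule, $E_\lambda(X)$ is generated by its spaces of weight $(v\lambda,w\lambda)$, for $v,w\in W_0$.*

We call these its *extremal spaces*.

Functions on $X$ pair with $U_X$. Since $X_w$ is the reduced image of the connected pro-smooth scheme $P_{s_1}\times\dots\times P_{s_n}$, a function vanishes on $X$ exactly when it is orthogonal to $U_X$.

## 4. Symbols and lattices

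### 4.1. Symbols

Consider the largest finite-dimensional $\mathfrak g_{\mathbb Q}[\varepsilon]$-module generated by a vector $\eta_i$ with
$$\mathfrak n^+[\varepsilon]\,\eta_i=0,\qquad h(\varepsilon)\,\eta_i=\omega_i(h(0))\,\eta_i\quad\text{for }h\in\operatorname{Lie}(T)[\varepsilon].$$
This is the *local Weyl module* [CP]. Its integral form $W_i=\operatorname{Dist}(JG)\eta_i$ is a graded jet representation of rank $d_i$. Let $W_i^o$ be the analogous right module, with generator $\eta_i^o$. Put
$$\mathbb W_i=(W_i\otimes W_i^o)[t^{\pm1}],\qquad o_i=\eta_i\otimes\eta_i^o .$$
Then $\mathbb W_i$ is a $U$-bimodule.

Call $f\in\mathcal O(JG)$ of weight $\le\omega_i$ *primitive*, with *symbol* $\ell\in(W_i\otimes W_i^o)^*$, if
$$f(x1_{\omega_i}y)=\ell(x\eta_i\otimes\eta_i^oy)\qquad\text{for all }x,y\in\operatorname{Dist}(JG).$$
Let $\mathcal P_i$ be the group of primitive functions. Functions of weight $<\omega_i$ are primitive with symbol zero. Matrix coefficients of ordinary representations with weights $\le\omega_i$ are also primitive.

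**Lemma 5.**

(a) *The map $x1_{\omega_i}y\mapsto xo_iy$ is an isomorphism $\mathbb V_{\omega_i}\to\mathbb W_i$. It sends $E_{\omega_i}(L^+G)$ onto $(W_i\otimes W_i^o)[t]$.*

(b) *Every homogeneous $\ell$ is the symbol of a homogeneous primitive function.*

*Proof.* (a) Lemma 2 gives a map $V(\omega_i)\to W_i[t^{\pm1}]$. The generator of $R_{\omega_i}$ acts on the top weight space by a unit of degree $1$, so we may identify it with $t$. This changes basis elements at most by signs. Then $t\cdot1_{\omega_i}=(\alpha_i^\vee\otimes t)1_{\omega_i}$.

Thus $V^+=\operatorname{Dist}(L^+G)1_{\omega_i}$ is a $\mathbb Z[t]$-submodule of $V(\omega_i)$. By Lemma 3, $V(\omega_i)=V^+[t^{-1}]$. The map $V^+\to W_i[t]$ is surjective modulo $t$, hence surjective by the grading. On the other hand, $(V^+/tV^+)\otimes\mathbb Q$ is a quotient of $W_i\otimes\mathbb Q$ by the universal property. So $V(\omega_i)$ has rank at most $d_i$, and $V(\omega_i)\cong W_i[t^{\pm1}]$.

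The same argument applies on the right, and (B3)(c) gives the isomorphism. The image of $E_{\omega_i}(L^+G)$ contains $(W_i\otimes W_i^o)[t]$ by what we have just shown. It is contained in that module by Corollary 4, since its degrees are nonnegative.

(b) Compose $\ell$ with $t\mapsto0$ to get a functional on $E_{\omega_i}(L^+G)$. Extend it by zero on the rest of $B_{L^+G}$. The result kills $J_{\le\omega_i}\cap U_{L^+G}$ and all elements of large degree. So it is a matrix coefficient of a finite-dimensional graded $\mathfrak g_{\mathbb Q}[\varepsilon]$-module with weights $\le\omega_i$, and hence a regular function on $JG_{\mathbb Q}$. It is integral on distributions, so it is defined over $\mathbb Z$. Its symbol is $\ell$. ∎

For $\lambda=\omega_{i_1}+\dots+\omega_{i_m}$, let $\mathbb W_\lambda=\bigotimes_a\mathbb W_{i_a}$, with variables $t_1,\dots,t_m$. By Lemma 2 and (B3), there is an $R_\lambda$-linear map
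$$\Delta:\mathbb V_\lambda\to\mathbb W_\lambda,\qquad x1_\lambda y\mapsto x\,(o_{i_1}\otimes\dots\otimes o_{i_m})\,y .$$

For $F\in\mathcal O(JG)\otimes k((t))$ and a loop $g$, write $F(g)=\sum_nF[n](g)\,t^n$. If $F\in\mathcal P_i\otimes k((t))$, its symbol is a $\mathbb Z[t^{\pm1}]$-linear map $\mathbb W_i\to k((t))$.

Let $F_a\in\mathcal P_{i_a}\otimes k((t))$ have symbols $\ell_a$. We call $F_1[j_1]\cdots F_m[j_m]$ a *monomial of weight $\lambda$*. It kills $J_{\le\lambda}$ by Lemma 2. On a tensor product of modules with weights $\le\omega_{i_a}$, the projector $1_\lambda$ is the tensor product of the projectors $1_{\omega_{i_a}}$. Hence, for $x\in\mathbb V_\lambda$,
$$\big\langle F_1[j_1]\cdots F_m[j_m],\,x\big\rangle=\text{the coefficient of }t_1^{j_1}\cdots t_m^{j_m}\text{ in }(\ell_1\otimes\dots\otimes\ell_m)(\Delta x). \tag{4.1}$$

### 4.2. The lattices $E_\lambda(X)$

Let $D_{i,v,w}(g)$ be the coefficient of $\dot v\eta_i$ in $g\dot w\eta_i$, computed in the ordinary Weyl module of highest weight $\omega_i$. This generalized minor is primitive. Its symbol is the coordinate of $\dot vo_i\dot w^{-1}$.

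Let $\gamma_i(v,w)$ be the least valuation of $D_{i,v,w}$ on $X(\bar k)$. Call $X$ *balanced* if, for each $(v,w)$, these $r$ minima are attained at a common point. Every $X_w$ is balanced, because it is irreducible.

Put
$$\tilde A=\mathbb Z[t_1,\dots,t_m],\qquad A_\lambda=R_\lambda\cap\tilde A,\qquad \delta=\prod_{a<b}(t_a-t_b),$$
and write $E_i(X)=E_{\omega_i}(X)$ and $E_\lambda^\otimes(X)=\bigotimes_aE_{i_a}(X)$.

**Proposition 6.** *Let $X$ be balanced.*

(a) *The extremal spaces of $E_\lambda(X)$ are $A_\lambda\cdot\prod_at_a^{\gamma_{i_a}(v,w)}\cdot\dot v1_\lambda\dot w^{-1}$.*

(b) *The module $E_\lambda(X)$ has an $A_\lambda$-basis that is an $R_\lambda$-basis of $\mathbb V_\lambda$.*

(c) *We have $\Delta E_\lambda(X)\subset E^\otimes_\lambda(X)$, and $\Delta$ induces an isomorphism*
$$E_\lambda(X)\otimes_{A_\lambda}\tilde A[\delta^{-1}]\cong E_\lambda^\otimes(X)[\delta^{-1}].$$

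(d) *After base change to any field, $\Delta$ is injective and $E_\lambda(X)=\Delta^{-1}\big(E_\lambda^\otimes(X)\big)$.*

*Proof.* (a) By (4.1), the monomials of weight $\lambda$ in the functions $D_{i,v,w}[j]$ extract the coefficients of $\rho$ from $\rho\,\dot v1_\lambda\dot w^{-1}$, for $\rho\in R_\lambda$. They vanish on all elements of $B$ outside this extremal space.

The functions $D_{i,v,w}[j]$ with $j<\gamma_i(v,w)$ vanish on $X$. The remaining ones are algebraically independent on $X$. Indeed, take a point at which all the minima are attained. Multiplying it by $L^+T$ multiplies the $r$ minors by arbitrary units, since $G$ is simply connected.

This proves (a) over $k$. Both sides are spanned by basis elements, so (a) holds over $\mathbb Z$. By Corollary 4, $E_\lambda(X)$ is an $A_\lambda$-module, each $E_i(X)$ is finitely generated, and $\Delta E_\lambda(X)\subset E_\lambda^\otimes(X)$.

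*Surjectivity in (c).* We use the factorization argument of [CP]. Let $C$ be a localization of $\tilde A$ at a prime not containing $\delta$, and put $N=C\cdot\Delta E_\lambda(X)$.

Let $\alpha$ be a root and $h\in C[t]$, with $t\mid h$ if $\alpha<0$. The module $N$ is stable on both sides under the root element $x_\alpha(c\,h(t))$, coefficientwise in the indeterminate $c$. By the Chinese remainder theorem, there is $h_a\in C[t]$ congruent to $1$ modulo a high power of $t-t_a$, and to $0$ modulo high powers of the $t-t_b$ with $b\ne a$. Then $x_\alpha(c\,hh_a)$ acts as $x_\alpha(c\,h)$ on the $a$-th tensor factor and trivially on the others. So $N$ is stable under the left and right actions of $U^+$ on each factor separately.

If $t_a$ is a unit of $C$, these root elements act on the $a$-th factor through all root subgroups of $JG$. Each extremal generator from (a) then generates all of $\mathbb W_{i_a}\otimes C$. At most one $t_a$ is a non-unit. Summing over $(v,w)$ and applying Corollary 4 to that factor gives $N=E_\lambda^\otimes(X)\otimes C$.

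In particular, $\Delta$ becomes surjective over the fraction field of $\tilde A$. By the rank formula in (B3)(c), it becomes bijective there.

(b) For each $i$ occurring in $\lambda$, let $\operatorname{val}_i$ be the order of vanishing along $t_a=0$, where $i_a=i$. Let $C_i\subset\operatorname{Frac}R_\lambda$ be its valuation ring. For any Schubert union $Y$, put
$$\kappa_i(p,q)=\inf\{\operatorname{val}_i(s_c):x_ps_cy_q\in B_Y\}.$$
These numbers are finite. They are not $+\infty$, because $Y\supset I$ and $E_\lambda(I)$ spans $\mathbb V_\lambda$ generically. They are not $-\infty$, because $Y$ lies in some $X_w$, the module $E^\otimes_\lambda(X_w)$ is finitely generated, and $\Delta$ is generically invertible.

Let $\hat S_Y$ be the set of $x_ps_cy_q$ with $\operatorname{val}_i(s_c)\ge\kappa_i(p,q)$ for all $i$. Its span is
$$\hat E(Y)=\bigoplus_{p,q}A_\lambda\prod_at_a^{\kappa_{i_a}(p,q)}\,x_py_q=\mathbb V_\lambda\cap\bigcap_iC_iE_\lambda(Y).$$
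The last expression shows that $\hat E(Y)$ is stable under every left or right operator from $U$ that preserves $E_\lambda(Y)$.

We claim that the sets $\hat S_Y$ form a Demazure family. Fix $q$ and an $s$-string $p_0,\dots,p_l$ in $\mathfrak B_\lambda$. By (B3)(d), we may rescale the $x_{p_j}$ so that $\tilde f_s$ does not change $c$. Let $\Gamma_j=\{c:x_{p_j}s_cy_q\in B_Y\}$. Lemma 1 says that $\Gamma_0\supset\Gamma_1=\dots=\Gamma_l$, and that replacing $Y$ by $P_sY$ replaces every $\Gamma_j$ by $\Gamma_0$. Both statements pass to $\hat S_Y$. This proves the claim, and the same argument works on the right.

By Lemma 3, $\hat E(X)$ is generated by its extremal spaces. By (a), these are the extremal spaces of $E_\lambda(X)$. So $E_\lambda(X)=\hat E(X)$, which proves (b).

(c) The map is now a surjection between free modules of equal rank, hence an isomorphism.

(d) Injectivity follows from (b) and (c). Suppose that $\Delta x\in E_\lambda^\otimes(X)\otimes k$. By (c), the coordinates of $x$ in the basis from (b) lie in $(R_\lambda\otimes k)\cap k[t_1,\dots,t_m,\delta^{-1}]$. Since $\delta$ is coprime to $t_1\cdots t_m$, they are polynomials. ∎

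## 5. Equations over a field

Let $X$ be a balanced Schubert union over a field $k$. In this section all modules are base changed to $k$.

Let $\mathcal O(X)_\pi$ be the space of functions orthogonal to $J_\pi\cap U_X$. By Lemma 2, these spaces exhaust $\mathcal O(X)$. If $\lambda$ is maximal in $\pi$, there is an injection into the graded dual
$$\mathcal O(X)_\pi/\mathcal O(X)_{\pi\setminus\lambda}\hookrightarrow E_\lambda(X)^\vee . \tag{5.1}$$

Say that $F$ is *integral on $X$* if $F[j]$ vanishes on $X$ for all $j<0$. A *system for $X$ in weight $\omega_i$* is a family in $\mathcal P_i\otimes k((t))$ that is integral on $X$ and whose symbols form a $k[[t]]$-basis of $\operatorname{Hom}_{k[t]}(E_i(X),k[[t]])$.

**Proposition 7.**

(i) *Suppose systems are given for all $\omega_i$ occurring in elements of $\pi$. Then $\mathcal O(X)_\pi$ is spanned by the monomials in their coefficients whose weight lies in $\pi$.*

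(ii) *Systems exist in every weight $\omega_i$.*

(iii) *For any choice of systems and any $k$-algebra $R$, the set $X(R)$ consists of the $g\in LG(R)$ with $F(g)\in R[[t]]$ for all members $F$.*

*Proof.* (i) By (4.1), the monomials of weight $\lambda$ induce a spanning set of the graded dual of $E_\lambda^\otimes(X)$. Since $\Delta$ is injective, they span $E_\lambda(X)^\vee$. Use (5.1) and induct on $\pi$.

(ii) Induct on the height of $\omega_i$. Every fundamental weight occurring in a dominant $\lambda<\omega_i$ has smaller height. By Lemma 5(b), choose $F$ whose symbol is a prescribed member of a basis of $\operatorname{Hom}_{k[t]}(E_i(X),k[[t]])$.

Suppose that $F$ has a pole of order $l>0$ on $X$. By the choice of symbol, $F[-l]$ is orthogonal to $E_i(X)$. So it lies in $\mathcal O(X)_{<\omega_i}$. By (i), it is a combination of monomials $\prod_aF_a[j_a]$ of weight $<\omega_i$ in the systems already constructed.

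Let $\Phi$ be the same combination of the products $\prod_a\partial^{(j_a)}F_a$, where $\partial^{(j)}$ is the divided derivative. Differentiation preserves the bounds on weights, because it is induced by the homomorphism $g(\varepsilon)\mapsto g(\varepsilon+\varepsilon')$. So $\Phi$ has weight $<\omega_i$. It is integral on $X$, and $\Phi[0]=F[-l]$ on $X$.

Thus $F-t^{-l}\Phi$ has the same symbol as $F$ and a smaller pole order on $X$. Repeat until there is no pole.

(iii) Since $G$ is simply connected, its affine flag variety is the colimit of its reduced Schubert varieties [Fa; PR, Theorem 6.1]. So every $R$-point of $LG$ lies in some $Y=X_w$ containing $X$. Let $\mathfrak b\subset\mathcal O(Y)$ be the ideal of $X$. Let $\mathfrak a\subset\mathfrak b$ be the ideal generated by the $F[j]$ with $j<0$.

We show that $\mathfrak b\cap\mathcal O(Y)_\pi\subset\mathfrak a$, by induction on $\pi$. Let $\lambda$ be maximal in $\pi$. An element $\phi$ of $\mathfrak b\cap\mathcal O(Y)_\pi$ induces a functional on $E_\lambda(Y)/E_\lambda(X)$. By Proposition 6(d), this graded space embeds in $E_\lambda^\otimes(Y)/E_\lambda^\otimes(X)$.

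The $F[j]$ with $j<0$ span the dual of $E_i(Y)/E_i(X)$. So the graded dual of $E_\lambda^\otimes(Y)/E_\lambda^\otimes(X)$ is spanned by monomials with one such factor, the other factors being coefficients of systems for $Y$. These monomials lie in $\mathfrak a$. Subtracting a combination of them moves $\phi$ into $\mathcal O(Y)_{\pi\setminus\lambda}$. Hence $\mathfrak a=\mathfrak b$. ∎

**Proof of Theorem A.** Each inclusion in the theorem is a closed condition that holds on $IwI$, hence on $X_w$.

Conversely, let $F$ belong to a system for $X_w$. Write $F(g)=\langle v^*,gv\rangle$, with $v\in V((t))$, $v^*\in V^*((t))$ and $V$ fundamental. For large $N'$ and $N$, put
$$\Lambda=k[[t]]\cdot Iv+t^NV[[t]],\qquad\Lambda'=\{y\in t^{-N'}V[[t]]:\langle v^*,Iy\rangle\subset k[[t]]\}.$$
These are $I$-stable lattices, and $w\Lambda\subset\Lambda'$ because $F$ is integral on $IwI$. The inclusion $g\Lambda_R\subset\Lambda'_R$ implies $F(g)\in R[[t]]$. Take direct sums over each system and apply Proposition 7(iii). ∎

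### Admissible loci

By the universal property, $W_i$ and $W_i^o$ extend to $J\tilde G$. The group $J\tilde T$ acts on their generators through $\omega_i$ evaluated at $\varepsilon=0$.

Let $P\supset I$ be a parahoric subgroup of $LG$. It is itself a Schubert variety. Let $X(\mu)\subset LG$ be the reduced closure of
$$\bigcup_{\mu'\in W_0\mu}P\,t^{\mu'}P\,t^{-\mu}.$$
Then $X(\mu)\,t^\mu L^+T'$ is the preimage in $L\tilde G$ of the admissible locus.

Let $\tau\in LG\cdot t^\mu$ represent the element of length zero in this component. Then $Y=X(\mu)t^\mu\tau^{-1}$ is a Schubert union, and $X(\mu)$ is its right translate by $n=\tau t^{-\mu}\in LG$. Right translation by $n$ preserves $\mathcal P_i\otimes k((t))$, and it acts on symbols through the right action on $\mathbb W_i$. So Propositions 6 and 7 carry over from $Y$ to $X(\mu)$, with $E_\lambda(X(\mu))=E_\lambda(Y)n$, once we know that $Y$ is balanced.

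**Lemma 8.** *The union $Y$ is balanced, and*
$$\Delta E_\lambda(X(\mu))=\prod_at_a^{-n_{i_a}}\cdot\Delta E_\lambda(P)\cdot t^{-\mu}.$$

*Proof.* Let $\gamma_i(v,w)$ be the minimal valuations of the minors on $P$. The $P$-lattice generated by $\dot w\eta_i$ in the ordinary Weyl module is a sum of weight spaces. So $t^{\mu'}$ maps it into $t^{-n_i}$ times itself. Hence $D_{i,v,w}$ has valuation at least $\gamma_i(v,w)-n_i$ on $Pt^{\mu'}P$. Equality holds for all $i$ at $t^{vw_0\mu}p$, for generic $p\in P$.

Right multiplication by $\tau^{-1}$ permutes the families of minors, up to signs and powers of $t$. So $Y$ is balanced. By Proposition 6(a), the modules $\Delta E_\lambda(Y)$ and $\prod_at_a^{-n_{i_a}}\Delta E_\lambda(P)\tau^{-1}$ have the same extremal spaces. Both are generated by these spaces as $U^+$-bimodules, since $\tau$ normalizes $I$. ∎

**Proof of Theorem B.** Take $P=L^+G$.

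(1) By Lemmas 5 and 8, the lattice $E_i$ of the preimage of $\mathrm{Gr}_{\le\mu}$ is $t^{-n_i}(W_i\otimes W_i^o)[t]$. Choose homogeneous $f_{ij}\in\mathcal P_i$ whose symbols form a basis. Run the construction in Proposition 7(ii) from $t^{n_i}f_{ij}$, keeping all terms homogeneous.

For dominant $\lambda\le\omega_i$ we have $-\langle\lambda,w_0\mu\rangle\le n_i$. By induction, each correction $t^{-l}\Phi$ therefore lies in $t^{n_i-1}\mathcal O(JG)\otimes k[t^{-1}]$. Homogeneity gives the stated form of the equations. Now apply Proposition 7(iii).

(2) In types $A$ and $C$, we have $\langle\omega_i,\theta^\vee\rangle=1$ for all $i$, where $\theta$ is the highest root. So $\mathfrak g_{-\theta}\otimes\varepsilon$ kills $\eta_i$, and hence so does $\mathfrak g\otimes\varepsilon$. Thus $W_i$ is the ordinary Weyl module.

In every characteristic, this module embeds in the $i$-th exterior power of the standard representation. In type $A$ the two are equal. In type $C$ the exterior power has a Weyl filtration [Do]. The same holds for $W_i^o$ and the dual.

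So the symbols of the $i\times i$ minors span $(W_i\otimes W_i^o)^*$. Extend $\omega_i$ to $\tilde T$ as the highest weight of the exterior power, so that $-n_i=\mu_1+\dots+\mu_i$. By Lemma 8, the functions
$$h\mapsto t^{n_i}\cdot(\text{an }i\times i\text{ minor of }ht^\mu)$$
contain a system for $X(\mu)$.

Suppose $g$ satisfies the conditions in (2). The condition on $\chi$ gives $g=ht^\mu c$, with $h\in LG(R)$ and $c\in L^+T'(R)$. The conditions on minors and Proposition 7(iii) then give $h\in X(\mu)(R)$. The converse is clear.

The Finkelberg–Mirković scheme lies between $\mathrm{Gr}_{\le\mu}$ and the scheme defined in (2), so it is reduced. ∎

## 6. Local models

We lift systems to $O$. We treat two cases together.

- In the *auxiliary case*, $z=u$ and $\mu=0$. Put $\mathcal M=L^+\mathcal G$.
- In the *main case*, $z=u-\varpi$. Let $\tilde M\subset L\tilde{\mathcal G}$ be the preimage of $M_\mu$, and put $\mathcal M=\{h\in L\mathcal G:hz^\mu\in\tilde M\}$. Then $\tilde M\cong\mathcal M\times L^+T'$.

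In both cases $\mathcal M$ is a flat affine $O$-scheme. Let $P$ be the given parahoric subgroup. By flatness of $L^+\mathcal G$, the special fibre $\mathcal M_k$ contains $X(\mu)$, formed for $P$ in the variable $u$. In the auxiliary case the generic fibre $\mathcal M_K$ is $P$. In the main case it is $X(\mu)$, formed for $L^+G$ in the variable $z$.

Write $u_a$ for $t_a$, and let $z_a$ be the corresponding value of $z$. Define
$$\mathcal L_\lambda=\prod_az_a^{-n_{i_a}}\cdot\big(\Delta E_\lambda(P)\otimes O\big)\cdot z^{-\mu},\qquad\mathcal L_\lambda^\otimes=\bigotimes_a\mathcal L_{\omega_{i_a}}.$$
These modules have three properties.

**(L1)** The module $\mathcal L_\lambda$ is free over $A_\lambda\otimes O$. It lies in $\mathcal L_\lambda^\otimes$, and a basis of it is a basis of $\mathcal L_\lambda^\otimes[\delta^{-1}]$ over $O[z_1,\dots,z_m,\delta^{-1}]$. This is Proposition 6.

**(L2)** The reduction of $\mathcal L_\lambda$ modulo $\varpi$ is $\Delta E_\lambda(X(\mu))$. This is Lemma 8.

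**(L3)** The modules $\mathcal L_\lambda\otimes K$ and $\Delta E_\lambda(\mathcal M_K)$ have the same completion at $z_1=\dots=z_m=0$.

Property (L3) is clear in the auxiliary case. In the main case the $u_a$ are units in this completion, and $E_\lambda(P)$ agrees with $E_\lambda(L^+G)$ after inverting them. The module $\Delta E_\lambda(L^+G)$ is generated over $A_\lambda$ from $\bigotimes_a o_{i_a}$ by the root subgroups of $G(K[u])$. It is therefore invariant under translation of $u$. Now apply Lemma 8 over $K$.

An *$O$-system in weight $\omega_i$* is a family of elements of
$$\big(\mathcal P_i\otimes O[u^{\pm1},z^{-1}]\big)\cap\mathcal O(J\mathcal G)[z^{-1}]$$
that are integral on $\mathcal M$ and whose symbols form a basis of $\operatorname{Hom}_{O[u]}(\mathcal L_{\omega_i},O[u])$. Coefficients are now taken with respect to $z$. By (L2) and (L3), an $O$-system gives a system for $X(\mu)$ over $k$ and a system for $\mathcal M_K$ over $K$.

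**Lemma 9.** *Suppose $O$-systems are given for all $\omega_i$ occurring in elements of $\pi$. Let $\mathcal C_\pi\subset\mathcal O(\mathcal M)$ be the $O$-span of the monomials in their coefficients whose weight lies in $\pi$. Then*
$$\mathcal C_\pi=\mathcal O(\mathcal M)\cap\mathcal O(\mathcal M_K)_\pi .$$

*Proof.* By Proposition 7(i), $\mathcal C_\pi\otimes K=\mathcal O(\mathcal M_K)_\pi$. So it suffices to prove the following claim: if $\phi\in\mathcal C_\pi$ vanishes on $X(\mu)\subset\mathcal M_k$, then $\phi\in\varpi\mathcal C_\pi$. We prove the claim and the lemma together, by induction on $\pi$. Let $\lambda$ be maximal in $\pi$.

Call a functional $\mathcal L_\lambda^\otimes\to O$ *finite* if it kills $(z_1,\dots,z_m)^N\mathcal L_\lambda^\otimes$ for some $N$. By (4.1), the combinations of monomials of weight $\lambda$ give exactly the finite functionals. Let $\ell$ be the functional given by the weight-$\lambda$ terms in an expression for $\phi$. By (L2), $\ell(\mathcal L_\lambda)\subset\varpi O$.

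We extend $\varpi^{-1}\ell|_{\mathcal L_\lambda}$ to a finite functional $\ell'$. Write $x=\sum_j\rho_j(x)\xi_j$ in a basis of $\mathcal L_\lambda$. Then $\varpi^{-1}\ell(x)$ is a finite $O$-combination of coefficients of the polynomials $\rho_j(x)\in O[z_1,\dots,z_m]$.

By (L1), for large $N$ the maps $x\mapsto\delta^N\rho_j(x)$ extend to $O[z_1,\dots,z_m]$-linear maps on $\mathcal L_\lambda^\otimes$. Now $\delta=\prod_{a<b}(z_a-z_b)$ is homogeneous and nonzero modulo every prime. So multiplication by $\delta^N$ is split injective over $\mathbb Z$ in each degree. Each coefficient of $\rho_j$ is thus a fixed integer combination of coefficients of $\delta^N\rho_j$. This gives $\ell'$.

Let $\phi'\in\mathcal C_\pi$ correspond to $\ell'$. By (L3) and (5.1), $\phi-\varpi\phi'$ lies in $\mathcal O(\mathcal M)\cap\mathcal O(\mathcal M_K)_{\pi\setminus\lambda}$, which is $\mathcal C_{\pi\setminus\lambda}$ by induction. It vanishes on $X(\mu)$, so by induction it lies in $\varpi\mathcal C_{\pi\setminus\lambda}$. ∎

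**Lemma 10.** *$O$-systems exist in both cases.*

*Proof.* Suppose that each member of a basis of $\operatorname{Hom}(\mathcal L_{\omega_i},O[u])$ is the symbol of a primitive $F\in\mathcal O(J\mathcal G)[z^{-1}]$. We then induct as in Proposition 7(ii). The leading polar coefficient of $F$ on $\mathcal M$ lies in $\mathcal O(\mathcal M)\cap\mathcal O(\mathcal M_K)_{<\omega_i}$. By Lemma 9, this is $\mathcal C_{<\omega_i}$. So the correction $F\mapsto F-z^{-l}\Phi$ can be made over $O$. It remains to find the initial $F$.

In the auxiliary case $z=u$, and Lemma 5(b) provides $F$. The members of the resulting $O$-system lie in $\mathcal O(J\mathcal G)$. Indeed, the fibre of $J\mathcal G$ over $u=0$ is $\mathcal M$, and restriction to this fibre is the constant term. If $u^NF\in\mathcal O(J\mathcal G)$ with $N>0$, its constant term vanishes, so it is divisible by $u$.

In the main case, $\mathcal L_{\omega_i}[z^{-1}]=(E_i(P)\otimes O)[z^{-1}]$. To see this, note that both sides are free over $O[u,z^{-1}]$ and agree where $u\ne0$. They also agree over $K[[u]]$, by Corollary 4, because $z^\mu\in\tilde T(K[[u]])$ normalizes $I$ and acts on extremal vectors by units. So we can take for $F$ a suitable $O[u,z^{-1}]$-combination of the auxiliary system. ∎

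**Proof of Theorem C.** Each lattice inclusion in the theorem is a closed condition that holds on the orbit of $z^\mu$ over $K$. Hence it holds on $M_\mu$. We now exhibit finitely many inclusions that define $M_\mu$.

First take a basis of the characters $\chi$ of $\tilde G$, together with their inverses. For each of these use $\Lambda=O[u]$ and $\Lambda'=z^{\langle\chi,\mu\rangle}O[u]$. The resulting inclusions say that $g=hz^\mu c$, with $h\in L\mathcal G(R)$ and $c\in L^+T'(R)$.

Next let $F$ belong to an $O$-system in the main case. Extend it to $\tilde F\in\mathcal O(J\tilde{\mathcal G})[z^{-1}]$ by setting $\tilde F(hz^\mu c)=F(h)$ for $c\in JT'$. Conjugation by $JT'$ preserves bounds on weights. Since $O[u]$ is regular of dimension two, finitely generated reflexive $O[u]$-modules are projective. Therefore $\tilde F(g)=\langle v^*,gv\rangle$ for a fundamental representation $V$, with $v\in V[1/z]$ and $v^*\in V^*[1/z]$.

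The construction in the proof of Theorem A, with $L^+\tilde G$ in place of $I$, gives two stable lattices over $K[[z]]$. Intersect them with $V[1/z]$. This gives reflexive, hence projective, modules $\Lambda$ and $\Lambda'$ with
$$v\in\Lambda,\qquad v^*\in(\Lambda')^*,\qquad z^\mu\Lambda\subset\Lambda'.$$
They are stable under $L^+\tilde{\mathcal G}$, because that group is flat over $O$. The inclusion $g\Lambda_R\subset\Lambda'_R$ implies that $F(h)\in R[[z]]$.

Let $Z\supset M_\mu$ be defined by these finitely many inclusions. Proposition 7(iii) over $K$ gives $Z_K=M_{\mu,K}$. Over $k$, it shows that $Z_k$ lies in the reduced admissible locus. That locus lies in $M_{\mu,k}\subset Z_k$, so all three coincide.

Finally, intersect $Z$ with any closed subscheme of finite type containing $M_\mu$, and let $\mathcal I$ be the ideal of $M_\mu$ in the intersection. Then $\mathcal I[1/\varpi]=0$. Since $M_\mu$ is flat and the special fibres agree, also $\mathcal I=\varpi\mathcal I$. As $\mathcal I$ is coherent, $\mathcal I=0$. Hence $Z=M_\mu$. ∎
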